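# An integral motivic Atiyah–Bott formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Voevodsky motive, and hence the Chow groups, of the stack of $G$-bundles on a curve of any genus, for every split reductive group $G$. We invert only the characteristic and the torsion primes of $G$, and the latter cannot be avoided. For $GL_n$ this proves the conjecture of Hoskins and Pepin Lehalleur integrally. For semisimple $G$ it proves the Behrend–Dhillon formula in the Grothendieck ring of motives. The isomorphism is obtained by spreading generators of the integral homology of the affine Grassmannian over symmetric powers of the curve.

## 1. Introduction

Let $k$ be a perfect field of exponential characteristic $p$. Let $C$ be a smooth projective geometrically connected curve of genus $g$, with Jacobian $J$ and symmetric powers $C^{(n)}$. In Voevodsky's category $DM(k,R)$ write $\{j\}=(j)[2j]$ and
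$$Z(C,R\{e\})=\bigoplus_{n\ge0}M(C^{(n)})\{ne\}.$$

### Previous results

Anderson [An], extending a method of Bott [Bo], presented the integral equivariant cohomology of the affine Grassmannian of $GL_n$. This is the integral Chow ring of the stack of vector bundles on $\mathbb P^1$, described by Larson [La]. Yun and Zhu [YZ] described the homology of affine Grassmannians in all types.

In arbitrary genus, the rational cohomology of $\mathrm{Bun}_G$ is known by Atiyah–Bott [AB], Heinloth–Schmitt [HS] and Gaitsgory–Lurie [GL]; see [AD] for André motives. These results do not determine Chow groups. Two conjectures go beyond cohomology.

* Hoskins and Pepin Lehalleur [HPL1, Conj. 1.3] conjectured that, if $C(k)\neq\emptyset$,
$$M(\mathrm{Bun}_{GL_n}^d)\simeq M(J)\otimes M(B\mathbb G_m)\otimes\bigotimes_{i=1}^{n-1}Z(C,R\{i\}).$$
They proved this for $R=\mathbb Q$ in [HPL2], where the integral case is posed as an open question. A rational decomposition in families, for stable bundles of rank two, appears in [GS].
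* Behrend and Dhillon [BD] conjectured a product formula for the class of $\mathrm{Bun}_G$, for $G$ split semisimple. It is a motivic form of Weil's Tamagawa number conjecture. They proved it for $G=SL_n$ and for $C=\mathbb P^1$.

### New results

Let $G$ be split connected reductive, with maximal torus and Borel subgroup $T\subset B$, and with centre of dimension $s$. Let $H$ be the simply connected cover of its derived group, with exponents $e_1,\dots,e_r\geq 1$.

The *torsion primes* of $G$ are the primes dividing $|\pi_1(G)_{\rm tors}|$, together with the following primes for the simple factors of $H$:

| type | $A_n, C_n$ | $B_n\,(n\ge3),\ D_n\,(n\ge4),\ G_2$ | $F_4,E_6,E_7$ | $E_8$ |
|---|---|---|---|---|
| primes | none | 2 | 2, 3 | 2, 3, 5 |

Throughout, $R$ is a commutative ring in which $p$ and the torsion primes are invertible.

**Theorem A.** *Suppose $C(k)\ne\emptyset$. For every $\theta\in\pi_1(G)$ there is an isomorphism in $DM(k,R)$*
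$$M(\mathrm{Bun}_G^\theta)\simeq\big(M(J)\otimes M(B\mathbb G_m)\big)^{\otimes s}\otimes\bigotimes_{i=1}^rZ(C,R\{e_i\}).$$

For $GL_n$, $SL_n$ and $Sp_{2n}$ one may take $R=\mathbb Z[1/p]$, which is $\mathbb Z$ in characteristic zero. This proves the Hoskins–Pepin Lehalleur conjecture for every coefficient ring in which $p$ is invertible. To our knowledge, the theorem for general $G$ is new even when $R=\mathbb Q$. It fails at every torsion prime (§7.4).

We deduce it from a theorem for families, which needs no rational point. Suppose the derived group of $G$ is $H$. Let $C\to S$ be a smooth projective family of geometrically connected curves over a smooth connected quasi-projective variety. Let $F$ be a $T$-bundle on $C$, and $F_G$ the induced $G$-bundle. Let $\mathcal B_F\to S$ be the stack of $G$-bundles $E$ on the fibres, together with an isomorphism $E/H\simeq F_G/H$. For $\mathbf n\in\mathbb N^r$ put
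$$X_{\mathbf n}=C^{(n_1)}\times_S\dots\times_SC^{(n_r)},\qquad w(\mathbf n)=\sum n_ie_i,$$
using relative symmetric powers.

**Theorem B.** *The algebraic cycles constructed in §4 induce an isomorphism*
$$\Phi:\bigoplus_{\mathbf n\in\mathbb N^r}M(X_{\mathbf n})\{w(\mathbf n)\}\xrightarrow{\ \sim\ }M(\mathcal B_F).$$

In §7 we deduce the Chow groups of $\mathrm{Bun}_G$, including the universal stack over $\mathcal M_g$ for simply connected groups. For semisimple groups we also obtain the rational Chow ring and the Behrend–Dhillon formula in the Grothendieck ring of motives. Behrend and Dhillon state their conjecture in a quotient of the completed Grothendieck ring of *varieties*. We do not prove that finer statement.

### Method

We first replace $\mathcal B_F$ by the space of bundles with a rational trivialization. This adapts the contractibility theorem of Gaitsgory [Ga], in Barlev's formulation [Ba], and the nonabelian Poincaré duality of [GL].

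We then filter this space by the number of poles, and filter $X_{\mathbf n}$ by the number of distinct points. Our cycles respect these filtrations. On graded pieces, the theorem reduces to the fact that the homology of the affine Grassmannian is a polynomial ring. We never average over a symmetric group, so no denominators appear.

## 2. Motives of presheaves

By extension of scalars we may assume $R=\mathbb Z[1/N]$. By compact generation, a morphism is invertible if it is so over $\mathbb Z_{(\ell)}$ for each prime $\ell\nmid N$. Whenever we use descent, we fix such an $\ell$ and take $R=\mathbb Z_{(\ell)}$.

Test schemes are separated and of finite type over $k$. We use the stable ∞-categories $DM(X)=DM_{\rm cdh}(X,R)$ and their six operations [CD]. For $a:X\to\operatorname{Spec}k$ put $\omega_X=a^!R$. Then
$$M(X)=a_!\omega_X,\qquad CH_j(X)_R=\operatorname{Hom}(R_X\{j\},\omega_X).$$
The second identification respects proper pushforward and Gysin pullback [Jin].

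Extend $M$ by colimits to presheaves of spaces on test schemes. It takes products to tensor products. A map inverted by $M$ is an *$M$-equivalence*.

Unless qualified, "locally" refers to the ℓdh topology. This is generated by cdh covers and finite flat surjections of degree prime to $\ell$. We use five facts.

**(M1)** Local equivalences are $M$-equivalences, by ℓdh descent [Ke], [CD]. In particular this applies to a map of presheaves of sets that is bijective on reduced schemes.

**(M2)** Let $Y\to A$ be proper or smooth. Suppose every point of $A$ has a preimage with residue extension of finite degree prime to $\ell$. Then $Y\to A$ has sections locally.

In the proper case, flatten the closure of such a preimage of a generic point by a blow-up, and use noetherian induction. In the smooth case, henselize $A$ at a point, lift the residue extension to a finite flat local algebra, and apply Hensel's lemma.

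**(M3)** Let $Y\to A$ be proper and $A'\subset A$ closed, with preimage $Y'$. If $Y\setminus Y'\to A\setminus A'$ is bijective on geometric points, then $M(Y)/M(Y')\simeq M(A)/M(A')$. This follows from localization and invariance under universal homeomorphisms [EK].

**(M4)** Let $f:\mathcal Y\to\mathcal X$ be a map, and let $\mathcal X'\subset\mathcal X$ be a subpresheaf that locally contains every section. If $\mathcal Y\times_{\mathcal X}A\to A$ is an $M$-equivalence for all $A\to\mathcal X'$, then so is $f$. This follows from (M1) and universality of colimits.

**(M5)** Let $\mathcal D_c\subset DM(k)$ be generated under colimits and extensions by the $M(Y)\{j\}$ with $Y$ smooth and $j\ge c$. A fixed compact object has no nonzero maps to $\mathcal D_c$ when $c\gg0$ [HPL1, §2.3].

Quasi-compact opens of $\mathrm{Bun}_G$ and of $\mathcal B_F$ have the form $[X/GL_m]$ with $X$ smooth. Gysin triangles on the Čech nerve of $X$ show that removing a closed substack of codimension at least $c$ gives a map of motives with cone in $\mathcal D_c$. Vector bundle projections are $M$-equivalences. Hence our motives agree with those defined by finite-dimensional approximation in [HPL1], and $\operatorname{Hom}(M(-),R\{j\})=CH^j(-)_R$ for these stacks.

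## 3. Rational trivializations

### 3.1. Generic triviality

The following is a variant of results in [Se, §4.4].

**Lemma 3.1.** *Let $C$ be a smooth geometrically connected curve over a field $K\supset k$. Let $\ell\neq p$ be a prime that is not a torsion prime of $G$. Every $G$-torsor over $K(C)$ becomes trivial over $K'(C)$ for some finite extension $K'/K$ of degree prime to $\ell$.*

*Proof.* Passing to a limit, we may assume that $K$ is perfect with pro-$\ell$ Galois group. Put $L=K(C)$. We must show $H^1(L,G)=1$. The pro-$\ell$ extension $\bar K(C)$ of $L$ is a $C_1$ field by Tsen's theorem. So $\mathrm{Br}(L)$ is $\ell$-primary, and so is $H^1(L,T')$ for every torus $T'$.

Choose a central extension $1\to T_0\to\tilde G\to G\to1$, with $T_0$ a split torus and $\tilde G$ having derived group $H$. The cokernel of $X_*(T_0)\hookrightarrow X_*(\tilde G/H)$ is $\pi_1(G)$. So in suitable coordinates $T_0\to\tilde G/H$ is
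$$\mathbb G_m^a\to\mathbb G_m^a\times\mathbb G_m^s,\qquad(t_i)\mapsto((t_i^{m_i}),1),\tag{1}$$
where each $m_i$ is a product of torsion primes.

The obstruction to lifting a torsor to $\tilde G$ lies in $\mathrm{Br}(L)^a$. Its $i$-th component is killed by $m_i$, because the character $t_i^{m_i}$ extends to $\tilde G$. So the obstruction vanishes. By Hilbert 90 the lift reduces to $H$. We may therefore assume $G=H$ is simple.

In types $A$ and $C$ all torsors over fields are trivial.

In types $B$, $D$ and $G_2$ the prime $\ell$ is odd, so all quaternion algebras over $L$ split. Hence all octonion algebras split, which settles $G_2$. Also every smooth quadric of positive dimension has a point, since it contains a smooth conic. So the quadratic form of a Spin-torsor, which has trivial discriminant, is split. The torsor then reduces to a Borel subgroup and is trivial.

In the remaining types we use Steinberg's theorem: every class in $H^1(L,H)$ comes from $H^1(L,T')$ for some maximal torus $T'\subset H_L$ ([St, Thm. 11.1]; see [BS, §8.6] for imperfect fields). After an extension of degree prime to $\ell$, Galois acts on $X_*(T')$ through a Sylow $\ell$-subgroup $P$ of the Weyl group. By Hilbert 90 and corestriction, it suffices to show that $X_*(T')\otimes\mathbb Z_{(\ell)}$ is a summand of a permutation $P$-module.

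The group $P$ is trivial except for $(E_6,5)$, $(E_7,5)$, $(E_7,7)$ and $(E_8,7)$. In these cases it is generated by an $\ell$-cycle in a subsystem of type $D_5$, $A_7$, $A_7$ and $A_7$ respectively. The root lattice of the subsystem has discriminant 4 or 8. So over $\mathbb Z_{(\ell)}$ it splits off orthogonally, with $P$ acting trivially on the complement. Over $\mathbb Z_{(\ell)}$ it is also a summand of the permutation module of rank 5 or 8. ∎

### 3.2. The space of rational trivializations

Until §6 we work in the setting of Theorem B. For $A\to S$ write $C_A=C\times_SA$. A *domain* is an open subset of $C_A$ that surjects onto $A$. Domains are schematically dense.

For $E\in\mathcal B_F(A)$, let $I_E\to C_A$ be the scheme of isomorphisms $F_G\to E$ compatible with the given isomorphism modulo $H$. A faithful representation $G\subset SL(V)$ embeds $I_E$ as a closed subscheme of the vector bundle $W=\mathcal Hom(V_F,V_E)$.

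Let $\mathcal G(A)$ be the set of isomorphism classes of pairs $(E,\tau)$, where $\tau$ is a section of $I_E$ over a domain, taken up to shrinking the domain. Such pairs have no automorphisms.

Zariski-locally on $A$, a domain contains the complement of a relative effective divisor. Hence, Zariski-locally,
$$\tau\in H^0(C_A,W(D'))\quad\text{for some relative effective divisor }D'.\tag{2}$$

**Proposition 3.2.** *The map $\mathcal G\to\mathcal B_F$ is an $M$-equivalence.*

*Proof.* **Step 1: local surjectivity.** Let $E\in\mathcal B_F(A)$, and embed the flag bundle $E/B$ in a projective bundle $\mathbb P(W')$. Let $a\in A$. By Lemma 3.1, $E/B$ has a rational section over $C_{K'}$ for some $K'/\kappa(a)$ of degree prime to $\ell$. Represent it by a nonzero $\sigma\in H^0(C_{K'},W'(n))$. Take $n$ so large that $\mathrm{pr}_*W'(n)$ is a vector bundle whose formation commutes with base change.

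Let $A'$ be the reduced closure of $[\sigma]$ in $\mathbb P(\mathrm{pr}_*W'(n))$. It is proper over $A$, and its function field has degree prime to $\ell$ over $\kappa(a)$. The tautological section is nonzero on each fibre of $C_{A'}$, so it gives a section of $\mathbb P(W')$ over a domain. This section lies in $E/B$ because $C_{A'}$ is integral.

Now $B$-bundles and $T$-bundles are Zariski-locally trivial, and $G\to G/H$ has a section. So $E$ lifts to $\mathcal G$ Zariski-locally on $A'$. By noetherian induction, a finite disjoint union of such $A'$ satisfies (M2).

**Step 2: the fibres.** By (M4) it suffices to treat $A\to\mathcal B_F$ for which:

* $E$ lifts to $\mathcal G$;
* $F$ is trivial on a domain;
* some function $u$ on a domain is nonconstant on every geometric fibre.

The last two conditions hold Zariski-locally. For a variety $V$, let $\mathrm{Rat}(V)$ be the presheaf over $A$ of maps from domains to $V$, up to shrinking. Then $\mathcal G\times_{\mathcal B_F}A\simeq\mathrm{Rat}(H)$.

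First let $V\subset\mathbb A^n$ be a nonempty open set. Choose a polynomial $P\ne0$ vanishing on its complement, and an integer $b>\max(1,\deg P)$. Let $\mathcal R_j\subset\mathrm{Rat}(V)$ consist of the maps whose coordinates have all pole orders less than $j$ on every geometric fibre. These subpresheaves exhaust $\mathrm{Rat}(V)$. Put
$$h_j=(u^j,u^{jb},\dots,u^{jb^{n-1}}).$$

Take $f\in\mathcal R_j$, a geometric fibre, a pole of $u$ of order $v$ on it, and a scalar $t\ne0$. At that pole the $i$-th coordinate of $(1-t)f+th_j$ has pole order exactly $vjb^{i-1}$. Distinct monomials of $P$ therefore have distinct pole orders, and $P((1-t)f+th_j)\ne0$. For $t=0$ the map is $f$, which also lands generically in $V$.

So $\mathcal R_j\to\mathrm{Rat}(V)$ is $\mathbb A^1$-homotopic over $A$ to a map factoring through $A$. Write $\tilde M$ for the fibre of the map to $M(A)$. Then each map $\tilde M(\mathcal R_j)\to\tilde M(\mathrm{Rat}(V))$ is zero. The target is the colimit of the sources, so it vanishes by compact generation.

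Finally, $H$ is covered by finitely many translates $V_i$ of the big cell. Each intersection of these is isomorphic to a nonempty open subset of an affine space. The functor $\mathrm{Rat}$ preserves finite intersections, and $\bigcup\mathrm{Rat}(V_i)\subset\mathrm{Rat}(H)$ is a Zariski-local equivalence. Mayer–Vietoris gives $M(\mathrm{Rat}(H))\simeq M(A)$. ∎

## 4. The cycles

Let $\mathrm{Gr}=H((t))/H[[t]]$, $T_H=T\cap H$ and $\Lambda=X_*(T_H)$. The Iwahori orbits, or Schubert cells, are affine spaces. There are finitely many in each dimension, and the base point is the only one of dimension zero. The $T_H$-fixed points are the $t^\lambda$, for $\lambda\in\Lambda$.

The module $\Pi=CH_*(\mathrm{Gr})_R$ is free on the Schubert classes. This basis identifies it with $H_{2*}(\Omega H_c;R)$, where $H_c$ is the compact simply connected group of the same type. We give $\Pi$ the Pontryagin product, which is commutative.

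**Lemma 4.1** (Borel, Bott). *We have $\Pi=R[z_1,\dots,z_r]$ with $\deg z_i=e_i$.*

*Proof.* Let $\mathbb F$ be $\mathbb Q$ or a finite residue field of $R$. By [Bor], $H^*(H_c;\mathbb F)$ is an exterior algebra on generators of degrees $2e_i+1$. The cobar spectral sequence for $H_*(\Omega H_c;\mathbb F)$ therefore starts with a polynomial algebra on generators of total degrees $2e_i$, and collapses. So $\Pi\otimes\mathbb F$ is polynomial.

In each degree, the indecomposables of $\Pi$ thus have the same dimension over every such $\mathbb F$. Hence they are free over $R$. Lifts of a basis generate $\Pi$, and they are algebraically independent by comparison of ranks. ∎

For a relative effective divisor $D\subset C_X$, the Beilinson–Drinfeld Grassmannian over $X$ classifies pairs $(E,\tau)$ with $\tau$ defined away from $D$. We use its standard properties [Zhu, §3.1]. It is ind-projective over $X$. It turns disjoint unions of divisors into products. Its geometric fibres are $\prod_{x\in\operatorname{supp}D}\mathrm{Gr}$.

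The last identification uses uniformizers and trivializations of $F$. Changing these choices preserves each Schubert cell and each $t^\lambda$. It also commutes with $T_H$, which acts globally through automorphisms of $F$.

Write $\mathrm{Gr}_m\to C^{(m)}$ for the Grassmannian of the universal divisor. Write $\mathrm{Gr}_{\mathbf n}\to X_{\mathbf n}$ for that of the sum of the $r$ universal divisors. Both map to $\mathcal G$.

Express $z_i$ as a combination of Schubert varieties. The same combination of relative Schubert varieties is a cycle $\mathbf z_i$ on $\mathrm{Gr}_1$, of relative dimension $e_i$ over $C$. Over ordered configurations of distinct points, form the product cycle
$$\mathbf z_1^{\boxtimes n_1}\boxtimes\dots\boxtimes\mathbf z_r^{\boxtimes n_r}.$$
It is invariant under the free action of $\prod\mathfrak S_{n_i}$. So it descends, without denominators, to a cycle over the open part of $X_{\mathbf n}$ where the total divisor is reduced. Its closure defines
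$$\zeta_{\mathbf n}\in CH_{\dim X_{\mathbf n}+w(\mathbf n)}(\mathrm{Gr}_{\mathbf n})_R.$$

**Lemma 4.2.** *Let $\xi=(D_1,\dots,D_r)$ be a $\bar k$-point of $X_{\mathbf n}$, with $D_i=\sum_xn_i(x)\,x$. The Gysin restriction of $\zeta_{\mathbf n}$ to the fibre is*
$$\xi^!\zeta_{\mathbf n}=\mathop{\boxtimes}_x\ z_1^{n_1(x)}\cdots z_r^{n_r(x)}.\tag{3}$$

*Proof.* Assume $k=\bar k$ and $S$ connected. Let $Q$ be the fraction field of $CH^*_{T_H}(\mathrm{pt})$. After tensoring with $Q$, pushforward from the fixed locus is an isomorphism on equivariant Chow groups [Br]. Thus $CH^{T_H}_*(\mathrm{Gr})_R$, which is free on the Schubert classes, embeds in the group algebra $Q[\Lambda]$.

The images of the Schubert classes are computed by Bott–Samelson resolutions, so they do not depend on $k$. Over $\mathbb C$ the embedding respects Pontryagin products, because $\lambda\mapsto t^\lambda$ is a homomorphism to $\Omega H_c$. So, over any $k$, its image is a subring whose nonequivariant specialization is $\Pi$. Write
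$$z_i=\sum_\lambda c_{i,\lambda}[t^\lambda]$$
for the equivariant class of our chosen cycle.

Put $n=\sum n_i$. Pull $\zeta_{\mathbf n}$ back along the finite flat map $X'=C\times_S\dots\times_SC\to X_{\mathbf n}$, obtaining a $T_H$-invariant cycle $\zeta'$. Let $i(j)$ be the index of the divisor to which the $j$-th point contributes.

For $\boldsymbol\lambda\in\Lambda^n$, modifying $F$ by $\lambda_j$ at the $j$-th point defines a section $\sigma_{\boldsymbol\lambda}$ of the Grassmannian over $X'$. Its component at $x$ is $t^\mu$, where $\mu=\sum_{x_j=x}\lambda_j$. These sections cover the fixed locus. Localization gives a finite expression
$$\zeta'=\sum_{\boldsymbol\lambda}\sigma_{\boldsymbol\lambda*}(a_{\boldsymbol\lambda}),\qquad a_{\boldsymbol\lambda}\in CH^*(X')\otimes Q.$$

Let $a^0_{\boldsymbol\lambda}\in Q$ be the coefficient of $[X']$ in $a_{\boldsymbol\lambda}$. At any closed point $\xi'$ of $X'$, the restriction of $\zeta'$ is
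$$\sum_{\boldsymbol\lambda}a^0_{\boldsymbol\lambda}[\sigma_{\boldsymbol\lambda}(\xi')].$$
At a configuration of distinct points, the fixed points in this sum are distinct and the restriction is the product cycle. Hence $a^0_{\boldsymbol\lambda}=\prod_jc_{i(j),\lambda_j}$.

At an arbitrary point the same sum is therefore $\boxtimes_x\prod_{x_j=x}z_{i(j)}$, with products taken in $Q[\Lambda]$. The equivariant Chow group of the fibre is free, so this equality holds before localization. Forgetting equivariance gives (3). ∎

We now define $\Phi$. Write $X=X_{\mathbf n}$ and $w=w(\mathbf n)$. Let $Y_{\mathbf n}\subset\mathrm{Gr}_{\mathbf n}$ be a closed subscheme carrying $\zeta_{\mathbf n}$, with proper projection $\pi$ to $X$. Since $X$ is smooth, the class is a morphism
$$\omega_X\{w\}\to\pi_*\omega_{Y_{\mathbf n}}.$$
For any $q:X'\to X$, apply $q^!$ and push forward to $k$. This gives maps
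$$M(X')\{w\}\to M(Y_{\mathbf n}\times_XX')\to M(\mathcal G),\tag{4}$$
natural in $X'$. Take $X'=X$, sum over $\mathbf n$, and compose with $M(\mathcal G)\to M(\mathcal B_F)$. This is $\Phi$.

## 5. Proof of Theorem B

By Proposition 3.2 we may regard $\Phi$ as a map to $M(\mathcal G)$.

### 5.1. Filtering the target

The *poles* of a geometric point $(E,\tau)$ of $\mathcal G$ are the points of the curve where $\tau$ is not regular. Equivalently, they are the points where its component in $\mathrm{Gr}$ is not the base point.

**Lemma 5.1.** *Let $(E,\tau)\in\mathcal G(A)$, and let $D\subset C_A$ be a relative effective divisor. The set of points $a$ for which all poles of $\tau_a$ lie in $D_a$ is closed. If it is all of $A$ and $A$ is reduced, then $\tau$ extends over $C_A\setminus D$.*

*Proof.* Work Zariski-locally, with $D'$ as in (2) and $n=\deg D'$. The condition at $a$ says that $\tau_a\in H^0(W_a(nD_a))$. This is the vanishing at $a$ of the image of $\tau$ in the vector bundle $\mathrm{pr}_*\big(W(nD+D')/W(nD)\big)$.

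On a reduced scheme, a section that vanishes at every point is zero. In that case $\tau$ extends as a section of $W$ away from $D$. The extension lies in $I_E$ by schematic density. ∎

Let $\mathcal G_m\subset\mathcal G$ consist of the pairs with at most $m$ poles on each geometric fibre. By (2), $\mathcal G=\bigcup_m\mathcal G_m$. By Lemma 5.1, $M(\mathcal G_0)=M(S)$.

Fix $m\ge1$. Let $\mathrm{Gr}'_m\subset\mathrm{Gr}_m$ be the preimage of $\mathcal G_{m-1}$. We claim that
$$M(\mathrm{Gr}_m)/M(\mathrm{Gr}_m')\xrightarrow{\ \sim\ }M(\mathcal G_m)/M(\mathcal G_{m-1}).\tag{5}$$

By universality of colimits, it suffices to check this after base change along each $A\to\mathcal G_m$. Lemma 5.1 describes the resulting presheaves on reduced test schemes:

* $\mathrm{Gr}_m$ becomes the closed subset of $A\times_SC^{(m)}$ where the divisor contains all the poles.
* $\mathcal G_{m-1}$ becomes the closed subset $A'\subset A$ that is the image of the analogous subset of $A\times_SC^{(m-1)}$.

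Over $A\setminus A'$ there are exactly $m$ poles, so exactly one divisor of degree $m$ contains them. Now (M1) and (M3) prove (5).

Let $j:U\hookrightarrow C^{(m)}$ be the locus of reduced divisors, and let $a:C^{(m)}\to\operatorname{Spec}k$ be the structure map. The open complement $\mathrm{Gr}_m^\circ$ of $\mathrm{Gr}_m'$ lies over $U$. Its geometric fibres are $(\mathrm{Gr}\setminus\{\text{base point}\})^m$. By localization, (5) becomes
$$M(\mathcal G_m)/M(\mathcal G_{m-1})\simeq a_!j_*\mathcal N,\qquad\mathcal N=\operatorname*{colim}_Y\,(Y\to U)_*\omega_Y.\tag{6}$$
Here $Y$ runs over the closed subschemes of finite type of $\mathrm{Gr}_m^\circ$. We have used that $j_*$ preserves colimits.

### 5.2. Filtering the source

Let $X_{\mathbf n}^{\le m}\subset X_{\mathbf n}$ be the closed locus where $\sum D_i$ has at most $m$ distinct points. By (4), $\Phi$ is the colimit of compatible maps
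$$\Phi_m:\bigoplus_{\mathbf n}M(X_{\mathbf n}^{\le m})\{w(\mathbf n)\}\to M(\mathcal G_m).$$
The map $\Phi_0$ is the identity of $M(S)$. So it suffices to prove that the induced map $\mathrm{gr}_m\Phi$ on successive quotients is invertible for each $m\ge1$.

Let $\tilde X\subset X_{\mathbf n}\times_SC^{(m)}$ be the reduced closed locus where $\operatorname{supp}\sum D_i\subset\operatorname{supp}D$. The projection $\tilde X\to X_{\mathbf n}^{\le m}$ is proper. It is bijective on geometric points over the complement of $X_{\mathbf n}^{\le m-1}$.

The preimage of that complement is the finite étale cover $L_{\mathbf n}\to U$ that parametrizes labellings of the $m$ points by *nonzero* vectors in $\mathbb N^r$ with sum $\mathbf n$. Indeed, this cover maps to $X_{\mathbf n}\times_SU$ by a finite unramified map that is injective on geometric points. Such a map is a closed immersion, and it has the required image.

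For a finite étale map $\rho:L\to U$, write $\langle L\rangle=\rho_*\omega_L$. By (M3),
$$M(X_{\mathbf n}^{\le m})/M(X_{\mathbf n}^{\le m-1})\simeq a_!j_*\langle L_{\mathbf n}\rangle.$$

Restricting $\tau$ to the complement of $D$ gives a map $Y_{\mathbf n}\times_{X_{\mathbf n}}\tilde X\to\mathrm{Gr}_m$ over $C^{(m)}$. It lifts the map to $\mathcal G_m$, and it sends the part over $X_{\mathbf n}^{\le m-1}$ into $\mathrm{Gr}'_m$. By naturality of (4), we get $\mathrm{gr}_m\Phi=a_!j_*(\varphi)$ for a morphism
$$\varphi:\bigoplus_w\langle L_w\rangle\{w\}\to\mathcal N,\qquad L_w=\coprod_{w(\mathbf n)=w}L_{\mathbf n}.$$
Explicitly, $\varphi$ is given by pulling $\zeta_{\mathbf n}$ back over $L_{\mathbf n}$, pushing it to $\mathrm{Gr}_m|_U$, and restricting to $\mathrm{Gr}_m^\circ$. Each $L_w$ is finite over $U$, because all $e_i$ are positive.

### 5.3. The map $\varphi$ is invertible

For finite étale covers $L$ and $L'$ of the smooth variety $U$,
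$$\operatorname{Hom}\big(\langle L\rangle\{w\},\langle L'\rangle\{w'\}[i]\big)=H^{2(w'-w)+i}\big(L\times_UL',R(w'-w)\big).\tag{7}$$
This vanishes if $w'<w$. For $i=0$ it equals $CH^{w'-w}(L\times_UL')_R$.

Filter $\mathrm{Gr}_m^\circ$ by the total dimension $w$ of the Schubert cells at the $m$ points. Let $L'_w\to U$ be the finite étale cover that parametrizes labellings by *positive-dimensional* cells of total dimension $w$.

The $w$-th stratum is a Zariski-locally trivial $\mathbb A^w$-bundle over $L'_w$. To see this, choose a uniformizer and a trivialization of $F$ along the étale divisor, which is possible Zariski-locally on $L'_w$. The stratum is then a product of Weil restrictions of affine spaces.

So $\mathcal N$ has an exhaustive increasing filtration with quotients $\langle L'_w\rangle\{w\}$. The boundary maps vanish by (7), and hence
$$\mathcal N\simeq\bigoplus_w\langle L'_w\rangle\{w\}.$$
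By (7) again, $\varphi$ is a triangular matrix. Its entry from degree $w$ to degree $w'$ vanishes unless $0\le w'-w\le\dim U$.

The $w$-th diagonal entry is a locally constant $R$-valued function on $L_w\times_UL'_w$. Such functions compose by matrix multiplication on fibres. So invertibility can be checked at a $\bar k$-point of $U$. There, by (3), the entry sends a labelling $(\mathbf n(x))_x$ to
$$\bigotimes_x z_1^{n_1(x)}\cdots z_r^{n_r(x)}\in(\Pi_{>0})^{\otimes m},$$
expanded in products of Schubert classes.

By Lemma 4.1, the nonconstant monomials form a basis of $\Pi_{>0}$. So do the positive-dimensional Schubert classes. Hence the diagonal part $\varphi_0$ is invertible.

Write $\varphi=\varphi_0(1+\nu)$. The matrix $\nu$ strictly raises $w$, so $\nu^{\dim U+1}=0$ by (7). Thus $\varphi$ is invertible, and Theorem B is proved. ∎

**Remark 5.2.** The only property of the classes $\zeta_{\mathbf n}$ that we used is (3). This property is preserved by Gysin pullback along any morphism $S'\to S$ of smooth varieties. So the pulled-back classes give an isomorphism over $S'$. By (4), it forms a commutative square with $\Phi$.

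## 6. Proof of Theorem A

Now $C$ is a curve over $k$ with a rational point. Put $\mathsf Z=\bigotimes_iZ(C,R\{e_i\})$. Let $\mathcal L$ be the normalized Poincaré bundle on $C\times J$, and let $\mathcal P\simeq J\times B\mathbb G_m$ be the stack of line bundles of degree zero.

The bundle $\mathcal L\boxtimes\mathcal O(1)$ defines a map $P_n=J\times\mathbb P^n\to\mathcal P$. Zariski-locally on the target, $\operatorname{colim}_nP_n\to\mathcal P$ is a product with $\mathbb A^\infty\setminus0$. By (M4), every base change of it is an $M$-equivalence.

### 6.1. Simply connected derived group

In this case $G/H\simeq\mathbb G_m^s$, and $T\to G/H$ has a section. The rational point identifies $\mathrm{Bun}_{G/H}^\theta$ with $\mathcal P^s$. Over $S=P_n^s$, the universal $G/H$-bundle therefore lifts to a $T$-bundle $F$, and
$$\mathcal B_F=\mathrm{Bun}_G^\theta\times_{\mathcal P^s}P_n^s.$$
Theorem B gives $M(P_n^s)\otimes\mathsf Z\simeq M(\mathcal B_F)$.

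The construction of the cycles is Zariski-locally constant along $(\mathbb P^n)^s$. So the cycles for $n+1$ pull back to those for $n$. Taking the colimit gives $M(\mathcal P^s)\otimes\mathsf Z\simeq M(\mathrm{Bun}_G^\theta)$. This proves Theorem A in this case, which includes $GL_n$.

### 6.2. The general case

**Lemma 6.1.** *If $m$ is invertible in $R$, then multiplication by $m$ is an automorphism of $M(J)$.*

*Proof.* The locus of degree-zero line bundles with a section is the reduced origin, which has the expected codimension $g$. By Porteous' formula its class is $c_g(-\mathbf R\mathrm{pr}_*\mathcal L)$. Pull back along the flat map $(u,v)\mapsto nu-v$. This shows that the graph of multiplication by $n$ has class
$$\Gamma_n=c_g\big(-\mathbf R\mathrm{pr}_*(\mathcal L_1^{n}\otimes\mathcal L_2^{-1})\big)\in CH^g(J\times J).$$

The class $[\mathcal L_1]-1$ is nilpotent in $K_0(C\times J\times J)$. So the argument of $c_g$ is a finite sum $\sum_i\binom ni\xi_i$, whose total Chern class is $\prod_ic(\xi_i)^{\binom ni}$. It follows that $\Gamma_n=\sum_{i=0}^d\binom ni\gamma_i$ for some $d$ and some fixed integral classes $\gamma_i$.

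On integer-valued polynomials of degree at most $d$, the operator $f(n)\mapsto f(mn)$ is triangular with diagonal $1,m,\dots,m^d$. Apply Cayley–Hamilton and evaluate at $n=1$. Since $\Gamma_{m^j}=\Gamma_m^{\,j}$ as correspondences, we obtain $\prod_{i=0}^d(\Gamma_m-m^i)=0$. The constant term of this polynomial is a unit of $R$. ∎

Take $\tilde G$ as in (1), and lift $\theta$ to $\tilde\theta\in\pi_1(\tilde G)$. Put $\tilde{\mathcal B}=\mathrm{Bun}_{\tilde G}^{\tilde\theta}$, which maps to $\mathcal P^a\times\mathcal P^s$. Let $\mathcal B$ be its base change to $\{\mathcal O\}\times\mathcal P^s$. The argument of §6.1 gives
$$M(\mathcal B)\simeq M(\mathcal P^s)\otimes\mathsf Z.$$
It remains to show that $\mathcal B\to\mathrm{Bun}_G^\theta$ is an $M$-equivalence.

The group stack $\mathcal P^a=\mathrm{Bun}^0_{T_0}$ acts on $\tilde{\mathcal B}$. The action map
$$\alpha:\mathcal P^a\times\mathcal B\to\tilde{\mathcal B}$$
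is the base change of the endomorphism of $\mathcal P^{a+s}$ that raises the $i$-th line bundle to the power $m_i$, for $i\le a$.

This endomorphism lifts compatibly to each $P_n^{a+s}$. On the $i$-th factor, use multiplication by $m_i$ on $J$ and the $m_i$-th power of the coordinates on $\mathbb P^n$. The lift is an $M$-equivalence by Lemma 6.1 and the projective bundle formula. By Remark 5.2 and passage to the colimit, $\alpha$ is an $M$-equivalence.

The map $\alpha$ is $\mathcal P^a$-equivariant. Taking bar constructions, we find that $\mathcal B\to\tilde{\mathcal B}/\mathcal P^a$ is an $M$-equivalence, where the quotient is formed in presheaves. Two lifts of a $G$-bundle to $\tilde{\mathcal B}$ differ by a canonical $T_0$-bundle of degree zero. So this quotient is the image subpresheaf of $\tilde{\mathcal B}\to\mathrm{Bun}_G^\theta$.

By (M1), it now suffices to show that this last map is locally surjective. It is smooth, because its obstructions lie in $H^2(C,\mathcal O^a)=0$. By Lemma 3.1, a bundle on $C_K$ becomes generically trivial after an extension of degree prime to $\ell$. It then reduces to $B$, because $G/B$ is proper. The extension $\tilde G\to G$ splits over $B$, so the bundle lifts. Twisting at the rational point makes the degree of the lift equal to $\tilde\theta$.

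Field-valued points of an open substack $[X/GL_n]\subset\tilde{\mathcal B}$ lift to $X$. So the smooth case of (M2) applies, and Theorem A follows. ∎

## 7. Consequences

### 7.1. Chow groups

**Corollary 7.1.** *Under the hypotheses of Theorem A,*
$$CH^j(\mathrm{Bun}_G^\theta)_R\simeq\bigoplus_{\mathbf n}CH^{j-w(\mathbf n)}(\mathcal P^s\times X_{\mathbf n})_R.$$
*For $g\ge2$, let $\mathcal C\to\mathcal M_g$ be the universal curve, and let $\mathrm{Bun}_{H,g}$ be the universal stack of $H$-bundles. Then*
$$CH^j(\mathrm{Bun}_{H,g})_R\simeq\bigoplus_{\mathbf n}CH^{j-w(\mathbf n)}\big(\mathcal C^{(n_1)}\times_{\mathcal M_g}\dots\times_{\mathcal M_g}\mathcal C^{(n_r)}\big)_R.$$

*Proof.* Apply $\operatorname{Hom}(-,R\{j\})$. For the second statement use Theorem B, taking for $S$ a quasi-projective open in a vector bundle over $\mathcal M_g$ whose complement has codimension greater than $j$. ∎

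For $GL_n$ and $\mathbb P^1$ this recovers the additive structure of the ring of [An] and [La].

**Corollary 7.2.** *Suppose $g\ge2$, $C(k)\neq\emptyset$ and $\gcd(n,d)=1$. Let $N$ be the moduli space of stable bundles of rank $n$ and degree $d$. With $\mathbb Z[1/p]$-coefficients, $M(N)$ is a summand of a finite sum of motives $M(J\times X_{\mathbf n})\{j\}$.*

*Proof.* The stable locus is an open substack $N\times B\mathbb G_m$ of $\mathrm{Bun}^d_{GL_n}$. Extend the pullback of the diagonal of $N$ to a cycle on $N\times\mathrm{Bun}^d_{GL_n}$. This cycle gives a left inverse to $M(N)\to M(\mathrm{Bun}^d_{GL_n})$. Now use Theorem A and compactness of $M(N)$. ∎

### 7.2. The rational Chow ring

Let $G$ be semisimple and $R=\mathbb Q$. No rational point is assumed. Choose polynomial generators $f_i\in CH^{e_i+1}(BG)_{\mathbb Q}$. Evaluated on the universal bundle $\mathcal E$, they give a morphism
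$$M(\mathrm{Bun}_G^\theta)\to V:=\bigoplus_iM(C)\{e_i\}.$$
Using diagonals, we obtain $\Psi:M(\mathrm{Bun}_G^\theta)\to\prod_j\mathrm{Sym}^jV$. By (M5) this product is also the direct sum.

**Theorem 7.3.** *The map $\Psi$ is an isomorphism. Consequently there is a ring isomorphism*
$$\bigoplus_{\mathbf n}CH^{*-w(\mathbf n)}(C^{n_1+\dots+n_r})_{\mathbb Q,\ \prod\mathfrak S_{n_i}}\xrightarrow{\ \sim\ }CH^*(\mathrm{Bun}_G^\theta)_{\mathbb Q},\qquad\alpha\mapsto\mathrm{pr}_*\Big(\alpha\cdot\prod_jf_{i(j)}(\mathcal E_j)\Big).$$
*The left side consists of coinvariants and carries the external product. The bundle $\mathcal E_j$ is $\mathcal E$ pulled back from the $j$-th copy of $C$, and $i(j)$ takes each value $i$ exactly $n_i$ times.*

*Proof.* Finite field extension is conservative with rational coefficients, so we may assume $C(k)\ne\emptyset$. Both sides of $\Psi$ are then isomorphic to $\mathsf Z$, the source by Theorem A. The ℓ-adic cohomology of $\mathrm{Bun}_G^\theta$ is freely generated by the Künneth components of the $f_i(\mathcal E)$ [HS]. So $\Psi$ is an isomorphism on ℓ-adic homology.

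The Chow–Künneth decomposition of $C$ gives $\mathsf Z=\bigoplus_dh_d$. Here $h_d$ is a finite-dimensional Chow motive in Kimura's sense, with homology only in degree $d$. Homologically trivial endomorphisms of finite-dimensional motives are nilpotent [Ki]. Together with Cayley–Hamilton, this shows that the diagonal part $\Psi_0$ of $\Psi$ is invertible.

Write $\Psi=\Psi_0(1+\nu)$, where $\nu$ is homologically trivial. For fixed $d$, only finitely many $d'$ have $\operatorname{Hom}(h_d,h_{d'})\ne0$, by (M5). So all the maps $\nu^j|_{h_d}$ can be computed in a single finite block of $\nu$. That block is nilpotent by [Ki]. Hence $\sum_j(-\nu)^j$ is well defined and inverts $1+\nu$.

Apply $\operatorname{Hom}(-,\mathbb Q\{j\})$ to get the displayed map. It is multiplicative by the projection formula. ∎

### 7.3. The Behrend–Dhillon formula

Let $\mathrm{Fil}_{-c}\subset K_0(DM_{\rm gm}(k,R))$ be spanned by the objects of the thick subcategory generated by the $M^c(Y)\{j\}$ with $\dim Y+j\le-c$. Let $\widehat K$ be the completion for this filtration. The assignment $Y\mapsto[M^c(Y)]$ carries the stack classes of [BD] to $\widehat K$. Write $\mathbb L=[R\{1\}]$ and $Z(C,t)=\sum_n[C^{(n)}]t^n$.

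**Corollary 7.4.** *Let $G$ be split semisimple. Suppose that $R=\mathbb Q$, or $C(k)\neq\emptyset$, or $G$ is simply connected. Then in $\widehat K$*
$$[\mathrm{Bun}_G]=|\pi_1(G)|\ \mathbb L^{(g-1)\dim G}\prod_{i=1}^rZ(C,\mathbb L^{-e_i-1}),$$
*and all components have the same class.*

*Proof.* In the three cases, Theorems 7.3, A and B respectively give $M(\mathrm{Bun}_G^\theta)\simeq\mathsf Z$.

Fix $c$. Choose a quasi-compact open of $\mathrm{Bun}_G^\theta$, and an open subscheme $Y$ of a vector bundle over it, with both complements of codimension at least $c$. Modulo $\mathrm{Fil}_{-c}$,
$$\mathbb L^{(1-g)\dim G}[\mathrm{Bun}_G^\theta]\equiv\mathbb L^{-\dim Y}[Y]=[M(Y)^\vee].$$

The cone of $M(Y)\to\bigoplus_{w(\mathbf n)<c}M(X_{\mathbf n})\{w(\mathbf n)\}$ is compact. By (M5) it lies in the localizing subcategory generated by the $M(Y')\{j\}$ with $Y'$ smooth and $j\ge c$. Hence it lies in the thick subcategory they generate, and its dual has class in $\mathrm{Fil}_{-c}$.

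Finally, $M(C^{(n)})\{ne\}$ has dual $M(C^{(n)})\{-n(e+1)\}$. Let $c\to\infty$ and sum over $\theta$. ∎

### 7.4. Sharpness

Let $k=\mathbb C$ and let $\ell$ be a torsion prime of $G$. Constant bundles and restriction to a point exhibit $BG$ as a retract of $\mathrm{Bun}_G^0$. The integral homology of $BG$ has $\ell$-torsion [Bor]. The homology of $J$, of $B\mathbb G_m$ and of each $C^{(n)}$ is torsion-free [Ma]. Taking Betti realizations shows that the formula of Theorem A is false over $\mathbb Z_{(\ell)}$, for every curve.
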